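\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Cs}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathsf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title[Gibbs dynamics with a general potential]{Invariant Gibbs measures for the one dimensional\\ nonlinear Schr\"odinger equation with a general potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

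\begin{document}
\begin{abstract}
We consider the nonlinear Schr\"odinger equation on the line with a nonnegative, locally integrable potential and a real power $k>1$. We first prove almost sure global well-posedness and invariance of the defocusing Gibbs measure whenever this measure is given by the usual density with respect to the Gaussian measure. The power is arbitrary, and the potential needs neither smoothness nor an upper bound. A focusing counterpart is also given. We then treat Gibbs measures which are singular with respect to the Gaussian one. For bounded potentials we go slightly beyond the quintic power, which was the limit of the known results in infinite volume.
\end{abstract}
\maketitle

\section{Introduction}
This work has two aims. The first is to extend the theorem of Burq, Thomann and Tzvetkov \cite{BTT} on the harmonic oscillator to every power and every trap for which their definition of the Gibbs measure makes sense. The second is to deal with weak traps and with the untrapped equation, where that definition fails. We study
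\begin{equation}\label{nls}
i\partial_tu-Hu=\kappa|u|^{k-1}u,\qquad u(0)=f,\qquad H=-\partial_x^2+V(x),\qquad (t,x)\in\R\times\R,
\end{equation}
where $k>1$ is real and $\kappa=1$ (defocusing case) or $\kappa=-1$ (focusing case). Throughout the paper we assume
\[
V\in L^1_{loc}(\R),\qquad V\geq0,\qquad H\geq m^2\ \text{ for some }m>0 .
\]
The last condition ensures that the Gaussian measure $\mu$ associated with $H$ exists.

\subsection{The NLS with a trapping potential}
The study of Gibbs measures for NLS goes back to Lebowitz--Rose--Speer \cite{LRS} and Bourgain \cite{B94}. When $\mu(L^{k+1}(\R))=1$, the defocusing Gibbs measure is
\begin{equation}\label{gibbs}
d\rho(u)=Z^{-1}\exp\Big(-\frac1{k+1}\|u\|_{L^{k+1}}^{k+1}\Big)d\mu(u).
\end{equation}
For $V=x^2$, its invariance under an almost surely defined global flow was proved in \cite{BTT} for all odd $k$, together with the focusing cubic case. The same paper conjectures that $x^2$ can be replaced by any smooth potential which behaves like $x^2$. Dinh and Rougerie \cite{DR} treated smooth potentials of size $\la x\ra^a$, $a>1$, with symbol-type bounds on all derivatives. Their theorem concerns $k=3$, and they indicate that the method reaches $k<5$ if $a\leq2$ and $k<3+a$ if $a>2$. They leave larger powers as an open problem.

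Our first result solves this problem and proves the conjecture of \cite{BTT} for the remaining powers. We refer to Theorem~\ref{main} for a detailed statement.

\begin{theo}\label{T1}
Let $k>1$ and assume that $\mu(L^{k+1}(\R))=1$. Then the defocusing problem \eqref{nls} is globally well posed for $\mu$-almost every $f$, and its flow preserves the measure \eqref{gibbs}.

The focusing problem is almost surely globally well posed with respect to the Gibbs measure \eqref{foc} with a mass cut-off, and preserves it, as soon as the density of this measure lies in $L^r(d\mu)$ for some $r>1$.
\end{theo}

In the defocusing case the only hypothesis is that \eqref{gibbs} be meaningful. This holds, for instance, if $V\geq c|x|^a$ at infinity and $a(k+1)>4$. In the focusing case, for $V=|x|^a$ with $a>1$, the hypothesis on the density holds when $4/a-1<k<\min(5,2a+1)$, by \cite{RSTW,DRTW}.

In \cite{BTT} the nonlinear part of the solution has $\sigma<1/2$ derivatives ($\sigma<1/3$ if $k=3$). For the same Gaussian data and the equation without potential, Burq and Thomann \cite{BT} reach $\sigma<\min(\frac12,\frac{k-1}2)$ for all real $k>1$. With $\Hs^\sigma=D(H^{\sigma/2})$, we obtain the following.

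\begin{theo}\label{T3}
In the setting of Theorem~\ref{T1}, assume that $C^{-1}x^2\leq V\leq Cx^2$ for large $|x|$. Then almost surely $u-e^{-itH}f\in C(\R;\Hs^\sigma)$ for $\sigma<\min(\frac12,\frac{k-1}2)$. If $V=x^2$, this holds for $\sigma<\min(1,\frac{k-1}2)$.
\end{theo}

\subsection{Weak traps and the NLS without trap}
If $\mu(L^{k+1})=0$, Gibbs measures are defined by an infinite volume limit (see Section~\ref{S2}), and typical data may be unbounded. For constant $V$, strong solutions were constructed as limits of periodic solutions by Bourgain \cite{B00} for $k\leq3$, and by Bringmann and Staffilani \cite{BS} for $k\leq5$. The restriction has a simple origin. On $[-R,R]$ the quantity $|u|^{k-1}$ reaches the size $(\log R)^{2(k-1)/(k+3)}$, while the Gronwall argument tolerates only $\log R$.

\begin{theo}\label{T2}
Let $\kappa=1$ and let $\rho$ be a Gibbs measure. Then \eqref{nls} is globally well posed for $\rho$-almost every $f$, and its flow preserves $\rho$, in each of the following cases:
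\begin{enumerate}
\item[(i)] $1<k\leq5$, and $V$ is arbitrary;
\item[(ii)] $k>5$, and $V(x)\geq c(\log|x|)^{2(k-3)/(k-1)}$ for large $|x|$;
\item[(iii)] $5<k\leq5.02$, and $V$ is bounded.
\end{enumerate}
In particular, all powers are allowed if $V\geq c\log^2|x|$ at infinity.
\end{theo}

The number $5.02$ is not optimized. The point of (iii) is that the quintic power is not a true threshold: the highest peaks of $u$ disperse, so that the time average of $|u|^{k-1}$ is smaller than its maximum. One would like to have Theorem~\ref{T2} for all $V$ and all $k$. We have not been able to prove this. In particular, the case $V=1$, $k=7$ remains open.

We use no local Cauchy theory and no eigenfunction bounds. Existence follows from the Liouville equation and the superposition principle of Ambrosio and Trevisan \cite{AT}, a route to weak solutions developed by Ammari, Farhat and Sohinger \cite{AFS}. For uniqueness we estimate a weighted, frequency truncated mass of the difference of two solutions. This idea comes from \cite{B00,BS}, and we adapt it to the spectral cut-offs of a rough operator. Case (iii) needs two further ingredients: a bound on the linearized growth by local time averages, and a localized form of the one dimensional interaction Morawetz identity of \cite{PV,CGTz}.

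\subsection{Plan of the paper}
Section~\ref{S2} defines the measures and the solution spaces. The properties of the measures are proved in Section~\ref{S3}, and the functional calculus of $H$ is the subject of Section~\ref{S4}. Section~\ref{S5} contains the deterministic uniqueness and stability result. In Section~\ref{S6} we construct the flow and prove the invariance, up to one estimate for case (iii) which is established in Section~\ref{S7}. Theorem~\ref{T3} is proved in the appendix.

\section{Hamiltonian formulation and construction of the Gibbs measure}\label{S2}
We write $\|\cdot\|$ for the $L^2(\R)$ norm, $\la f,g\ra=\int f\bar g$, $(f,g)=\Re\la f,g\ra$ and $F(u)=|u|^{k-1}u$. Constants may depend on $k$ and $V$. The operator $H$ is defined by the form $q(h)=\int|h'|^2+V|h|^2$. Its form domain is $\Hs^1$, the space $C_0^\infty$ is a form core, and $D(H)\subset W^{2,1}_{loc}$. The Hamiltonian of \eqref{nls} is $\frac12q(u)+\frac\kappa{k+1}\int|u|^{k+1}$. For $\psi\in C_0^\infty(\R;\C)$ its derivative in the direction $\psi$ is
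\[
D_\psi(u)=(u,H\psi)+\kappa(F(u),\psi),\qquad H\psi=-\psi''+V\psi\in L^1 .
\]
This makes sense for any continuous $u$. The equation in the sense of distributions reads $\frac d{dt}(u,\psi)=D_{i\psi}(u)$.

Let $\Cs$ be the separable Banach space of continuous functions with $f(x)=o(\la x\ra^{1/4})$, normed by $\sup\la x\ra^{-1/4}|f|$. Choose real functions $e_n\in C_0^\infty$ forming a $q$-orthonormal basis of $\Hs^1$, and independent standard complex Gaussians $g_n$. The measure $\mu$ is the law of
\[
\varphi=\sum_{n\geq1}\sqrt2\,g_ne_n .
\]
It does not depend on the basis, and for $V=x^2$ it is the measure of \cite{BTT}. For a continuous linear functional $\ell$ we have
\begin{equation}\label{var}
\Ex|\ell(\varphi)|^2=2\sup_{q(h)\leq1}|\ell(h)|^2 .
\end{equation}
Since $\|h\|_{L^\infty}^2\leq\|h\|\|h'\|$ and $|h(x)-h(y)|\leq|x-y|^{1/2}\|h'\|$, Kolmogorov's criterion gives
\begin{equation}\label{hold}
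\sup_x\Ex\|\varphi\|^r_{C^{1/8}([x,x+1])}<\infty\qquad\text{for all }r<\infty .
\end{equation}
Thus $\mu(\Cs)=1$, and the series converges almost surely in $\Cs$ by the It\^o--Nisio theorem. We refer to \cite{Bog} for the standard facts on Gaussian measures that we use.

\smallskip\noindent$\bullet$ {\bf The defocusing case.} Set $d\rho_n=Z_n^{-1}\exp\big(-\frac1{k+1}\int_{-n}^n|u|^{k+1}\big)d\mu$. We call \emph{Gibbs measure} any weak limit point of $(\rho_n)$ on $\Cs$. Our results hold for each of them, so we do not need uniqueness of the limit. If $\mu(L^{k+1})=1$, the sequence converges to \eqref{gibbs} by dominated convergence.

\smallskip\noindent$\bullet$ {\bf The focusing case.} Assume that $\mu(L^{k+1})=1$ and that $H^{-1}$ is Hilbert--Schmidt. Let $Hh_n=\lambda_n^2h_n$ be an orthonormal eigenbasis. The renormalized mass $M(u)=\sum_n(|\la u,h_n\ra|^2-2\lambda_n^{-2})$ converges $\mu$-almost surely. For a bounded Borel function $\zeta\geq0$ we set
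\begin{equation}\label{foc}
d\rho(u)=Z^{-1}\zeta(M(u))\exp\Big(\frac1{k+1}\|u\|_{L^{k+1}}^{k+1}\Big)d\mu(u).
\end{equation}
We assume that $Z>0$ and that the density lies in $L^r(d\mu)$ for some $r>1$.

\begin{theo}\label{meas}
In the defocusing case the sequence $(\rho_n)$ is tight, and every Gibbs measure satisfies
\begin{equation}\label{tail}
\rho\big(\|u\|_{L^\infty([x,x+1])}>\lambda\big)\leq Ce^{-c\lambda^{(k+3)/2}},\qquad x\in\R,\ \lambda>0 .
\end{equation}
In both cases the Liouville equation holds: if $\psi_1,\dots,\psi_d\in C_0^\infty$ and $g\in C^1_b(\R^d)$, then
\begin{equation}\label{liou}
\int\sum_{j=1}^d\partial_jg\big((u,\psi_1),\dots,(u,\psi_d)\big)D_{i\psi_j}(u)\,d\rho(u)=0 .
\end{equation}
\end{theo}

For constant $V$ the bound \eqref{tail} is in \cite{BS}, with a different proof.

We turn to the solution spaces. Fix an even $\theta\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and set $S_N=\theta(\sqrt H/N)$ for $N\geq1$. By Section~\ref{S4} these operators act on $\Cs$. Let
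\[
\alpha=\tfrac18\min(1,k-1),\qquad\eta=\alpha/20,\qquad\eps=\eta/k,
\]
and let $Y\subset\Cs$ be defined by the norm
\[
\|f\|_Y=\sup_x\la x\ra^{-\eps}\|f\|_{C^{1/8}([x,x+1])}+\sup_{N\in2^{\N}}N^{\frac12-\eps}\big\|\la x\ra^{-\frac12-\eps}(1-S_N)f\big\| .
\]

\begin{defi}
For a compact interval $I$, let $\X(I)$ be the set of distributional solutions $u\in C(I;\Cs)\cap L^k(I;Y)$ of the equation such that
\begin{equation}\tag{A}
\int_I\sup_x\frac{|u(t,x)|^{k-1}}{\log(2+|x|)}\,dt<\infty .
\end{equation}
In case (iii) of Theorem~\ref{T2}, we replace (A) by the following condition (B). For every large dyadic $R$, with $E=\log R$ and $\delta=E^{-13/20}$,
\begin{gather}
\|u\|_{C^{1/8}(I\times[-R,R])}\leq E^k,\tag{B1}\\
\int_K\|u(t)\|_{L^\infty(J)}^{k-1}\,dt\leq\frac{\delta E}{\log E}\tag{B2}
\end{gather}
for all intervals $K\subset I$ and $J\subset[-R,R]$ with $|K|\leq\delta$ and $|J|\leq e^{\delta E}$.
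\end{defi}

Theorems~\ref{T1} and~\ref{T2} are meant in the following sense.

\begin{theo}\label{main}
Under the assumptions of Theorem~\ref{T1} or Theorem~\ref{T2}, there is a Borel set $\Sigma\subset\Cs$ with $\rho(\Sigma)=1$ and the following properties.
\begin{itemize}
\item For $f\in\Sigma$, the problem \eqref{nls} has a global solution $u(t)=\Phi(t)f$ which, for every compact interval $I\ni0$, is the unique solution in $\X(I)$. It depends on $f$ as in Proposition~\ref{stab}.
\item The maps $\Phi(t)$ form a group of Borel bijections of $\Sigma$, and $\rho(\Phi(t)A)=\rho(A)$ for every Borel set $A\subset\Sigma$.
\item In the defocusing case, for $\rho$-almost every $f$,
\begin{equation}\label{log}
|u(t,x)|\leq C(f)\log^{\frac2{k+3}}(2+|t|+|x|),\qquad(t,x)\in\R^2 .
\end{equation}
\end{itemize}
\end{theo}

\section{Proof of Theorem~\ref{meas}}\label{S3}
\subsection{Domination and concentration}
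Let $\rho_{n,d}$ be the probability measure on $\operatorname{span}_\C(e_1,\dots,e_d)$ whose Lebesgue density is proportional to $e^{-J_n}$, where $J_n(u)=\frac12q(u)+\frac1{k+1}\int_{-n}^n|u|^{k+1}$. Then $\rho_{n,d}\to\rho_n$ weakly as $d\to\infty$.

\begin{lemm}\label{dom}
Let $\Theta:\Cs\to[0,\infty]$ be a lower semicontinuous seminorm and let $r\geq1$. In the defocusing case, $\int\Theta^rd\nu\leq\int\Theta^rd\mu$ for $\nu=\rho_{n,d},\rho_n,\rho$. In the focusing case, $\|\Theta\|_{L^r(d\rho)}\leq C\|\Theta\|_{L^{Cr}(d\mu)}$.
\end{lemm}
\begin{proof}
By monotone convergence we may assume that $\Theta$ is continuous. Harg\'e's inequality \cite{Har} states that $\int gw\,d\gamma\leq\int g\,d\gamma\int w\,d\gamma$ if $\gamma$ is a centered Gaussian measure on $\R^d$, $g$ is convex, and $w$ is even and log-concave. Together with Jensen's inequality it gives
\[
\int\Theta^rd\rho_{n,d}\leq\Ex\,\Theta\Big(\sum_{j\leq d}\sqrt2g_je_j\Big)^r\leq\Ex\,\Theta(\varphi)^r .
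\]
This bound passes to weak limits. The focusing case is H\"older's inequality.
\end{proof}

By Fernique's theorem, $\Theta$ therefore has all moments under $\rho$ as soon as it is finite $\mu$-almost surely. Applying the lemma to $\sup_x\la x\ra^{-1/8}\|f\|_{C^{1/8}([x,x+1])}$, whose sublevel sets are compact in $\Cs$, we get the tightness of $(\rho_n)$.

The next proof is the Pr\'ekopa--Leindler argument of Maurey \cite{Mau} and Bobkov--Ledoux \cite{BL}.

\begin{lemm}\label{conc}
Let $\kappa=1$. Let $\Theta$ be a continuous seminorm on $\Cs$ such that, for some $r,K,n_0>0$,
\[
\Theta(h)^r\leq K\Big(q(h)+\int_{-n_0}^{n_0}|h|^{k+1}\Big),\qquad h\in C_0^\infty .
\]
Then $\rho\big(\Theta>2\int\Theta\,d\mu+\lambda\big)\leq2e^{-c\lambda^r/K}$ for $\lambda>0$, where $c$ depends only on $k$.
\end{lemm}
\begin{proof}
Let $n\geq n_0$, $A=\{\Theta\leq2\int\Theta\,d\mu\}$ and $A'=\{\Theta>2\int\Theta\,d\mu+\lambda\}$. By Lemma~\ref{dom}, $\rho_{n,d}(A)\geq1/2$. We have $\frac12(|a|^{p}+|b|^{p})\geq|\frac{a+b}2|^{p}+|\frac{a-b}2|^{p}$ for $p\geq2$. Hence, for $u\in A$ and $u'\in A'$ in the span of $e_1,\dots,e_d$,
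\[
\tfrac12\big(J_n(u)+J_n(u')\big)-J_n\big(\tfrac{u+u'}2\big)\geq J_n\big(\tfrac{u-u'}2\big)\geq c\lambda^r/K .
\]
The Pr\'ekopa--Leindler inequality gives $1\geq e^{c\lambda^r/K}(\rho_{n,d}(A)\rho_{n,d}(A'))^{1/2}$. Since $A'$ is open, the resulting bound passes to weak limits.
\end{proof}

On an interval $J$ of length one,
\[
\|h\|_{L^\infty(J)}^{\frac{k+3}2}\lesssim\int_J|h|^{\frac{k+3}2}+|h|^{\frac{k+1}2}|h'|\lesssim q(h)+\int_J|h|^{k+1}.
\]
Thus \eqref{tail} follows from Lemma~\ref{conc} and \eqref{hold}.

\subsection{The Liouville equation}
By mollification we may assume that $g\in C^2_b$. The Cameron--Martin formula gives $\int\partial_\psi G\,d\mu=\int G(u)(u,H\psi)\,d\mu$. In the defocusing case it follows that $\int\partial_\psi G\,d\rho_n=\int GD_\psi\,d\rho_n$ when $\psi$ is supported in $[-n,n]$. For large $n$, the integral in \eqref{liou} with $\rho_n$ in place of $\rho$ therefore equals
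\[
\sum_{j,l}(i\psi_j,\psi_l)\int\partial_l\partial_jg\,d\rho_n ,
\]
which vanishes by antisymmetry. The integrand in \eqref{liou} is continuous on $\Cs$, and it is uniformly integrable by Lemma~\ref{dom}. So we can pass to the limit.

In the focusing case, replace $F(u)$ by $\theta(|u|/n)F(u)$ in $D_\psi$, and the exponential in \eqref{foc} by the bounded weight $w_n=\exp\big(\int_{-n}^n\int_0^{|u(x)|}\theta(s/n)s^k\,ds\,dx\big)$. Suppose first that $\zeta\in C_0^\infty$. Since $M(u+s\psi)=M(u)+2s(u,\psi)+s^2\|\psi\|^2$, the same integration by parts produces one more term. Up to normalization it is
\[
2\int\zeta'(M)w_n\sum_j\partial_jg\,(u,i\psi_j)\,d\mu=-2\frac d{ds}\Big|_{s=0}\int\zeta'(M)w_n\,g\big((e^{is}u,\psi_j)_j\big)\,d\mu .
\]
It vanishes because $\mu$, $M$ and $w_n$ are invariant under $u\mapsto e^{is}u$. The truncated identity now says that a finite signed measure in the variable $M$ is zero, so it holds for every bounded Borel $\zeta$. We let $n\to\infty$ by dominated convergence. This completes the proof of Theorem~\ref{meas}.

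\subsection{Growth at infinity}
\begin{lemm}\label{growth}
Under the assumptions of Theorem~\ref{T1}, or of Theorem~\ref{T2} (i) or (ii),
\[
\int\sup_x\frac{|u(x)|^{k-1}}{\log(2+|x|)}\,d\rho(u)<\infty .
\]
\end{lemm}
\begin{proof}
In case (i) we have $\frac{k+3}2\geq k-1$, and it suffices to sum \eqref{tail} over the intervals $J_j=[j,j+1]$. In the other cases, by Lemma~\ref{dom} and Fernique's theorem, it suffices to show that $\varphi(x)=O(\log^{1/(k-1)}|x|)$ almost surely.

Assume $\mu(L^{k+1})=1$. For some $\nu\in(0,1)$ we have $\|f\|_{L^\infty(J_j)}\lesssim\|f\|_{L^{k+1}(J_j)}^\nu\|f\|_{C^{1/8}(J_j)}^{1-\nu}$. By \eqref{hold} and the equivalence of Gaussian moments,
\[
\sum_j\Ex\|\varphi\|_{L^\infty(J_j)}^{(k+1)/\nu}\lesssim\sum_j\Ex\|\varphi\|_{L^{k+1}(J_j)}^{k+1}<\infty .
\]
Hence $\varphi$ is almost surely bounded.

In case (ii), let $|x|$ be large and $l=(\log|x|)^{-(k-3)/(k-1)}$. Then
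\begin{equation}\label{loc}
|h(x)|^2\lesssim\int_x^{x+l}l^{-1}|h|^2+l|h'|^2\lesssim l\,q(h).
\end{equation}
By \eqref{var}, $|\varphi(x)|>C\log^{1/(k-1)}|x|$ has probability at most $|x|^{-3}$ if $C$ is large. We apply the Borel--Cantelli lemma to the points of $J_j\cap j^{-1}\mathbb Z$, $j\neq0$. Between these points the oscillation is bounded, since almost surely $\|\varphi\|_{C^{1/8}(J_j)}=O(\la j\ra^{1/8})$.
\end{proof}

\section{Functional calculus of $H$}\label{S4}
We say that a positive $C^1$ function $\varpi$ is a \emph{weight} if $|\varpi'|\leq C_0\varpi$ and $\varpi(x)\leq C_0\la x-y\ra\varpi(y)$. The functions $\la x\ra^s$ with $|s|\leq1$, and $\la(x-y)/R\ra^{-1}$ with $R\geq1$, are weights with a common $C_0$.

\begin{prop}\label{calc}
The operator $S_N$ extends to $L^2(\varpi^2dx)$ and, uniformly in $N\geq1$,
\begin{equation}\label{bern}
\|\varpi S_Nf\|+N^{-1}\|\varpi\partial_xS_Nf\|+N^{-2}\|\varpi HS_Nf\|\lesssim\|\varpi f\| .
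\end{equation}
Let $\nu\in[0,1]$. If $\|a\|_{C^\alpha([x,x+1])}\leq B\la x\ra^\nu$ for all $x$, then
\begin{equation}\label{comm}
\|\varpi[S_N,a]f\|\lesssim BN^{-\alpha}\|\varpi\la x\ra^\nu f\| .
\end{equation}
\end{prop}
\begin{proof}
Following \cite{CGT}, we write $S_N=\frac1{2\pi}\int\widehat\theta(t)U_{t/N}\,dt$ with $U_s=\cos(s\sqrt H)$. For $0\leq V\in L^1_{loc}$, the operator $U_s$ is a contraction of $L^2$ which enlarges supports by at most $|s|$; see \cite[Section 3]{CS}. Cut $\R$ into consecutive intervals $I_j$ of length $|s|$, and pick $x_j\in I_j$. Then
\[
U_s=\sum_{|i-j|\leq1}1_{I_i}U_s1_{I_j},\qquad[U_s,a]=\sum_{|i-j|\leq1}1_{I_i}[U_s,a-a(x_j)]1_{I_j}.
\]
On $I_i\cup I_j$, the functions $\varpi$ and $\la x\ra^\nu$ vary by a factor $O(\la s\ra)$, and $|a-a(x_j)|\lesssim B\la x_j\ra^\nu|s|^\alpha\la s\ra$. By almost orthogonality,
\[
\|\varpi U_sf\|\lesssim\la s\ra\|\varpi f\|,\qquad\|\varpi[U_s,a]f\|\lesssim B|s|^\alpha\la s\ra^3\|\varpi\la x\ra^\nu f\| .
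\]
Integrating in $t$ gives \eqref{comm} and the first bound in \eqref{bern}. The third follows in the same way with $\lambda^2\theta(\lambda)$ in place of $\theta$. For the second, take $f$ with compact support, $g=S_Nf$ and $\varpi_n=\min(\varpi,n)$. Testing $Hg$ against $\varpi_n^2g$ and using $V\geq0$, we get
\[
\|\varpi_ng'\|^2\leq\|\varpi_ng\|\|\varpi_nHg\|+2C_0\|\varpi_ng\|\|\varpi_ng'\| .
\]
We conclude by letting $n\to\infty$ and by density.
\end{proof}

Since $S_N=S_{2N}S_N$, we also have $\|\varpi\partial_xS_Nf\|\lesssim N\|\varpi S_Nf\|$. Let $\varpi=\la(x-y)/N\ra^{-1}$ and $g=S_Nf$. Then $\varpi g\in D(H)$ and
\begin{equation}\label{flux}
H(\varpi g)=\varpi Hg-2\varpi'g'-\varpi''g,\qquad\|2\varpi'g'+\varpi''g\|\lesssim\|\varpi g\| .
\end{equation}
The Sobolev embedding and \eqref{bern} give
\begin{equation}\label{point}
|S_Nf(y)|\lesssim N\|\la x-y\ra^{-1}S_Nf\|\lesssim N\|\la x-y\ra^{-1}f\| .
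\end{equation}
For $h\in\Hs^1$ we have $\|(1-S_N)h\|_{L^\infty}^2\leq\|(1-S_N)h\|\,q(h)^{1/2}\leq q(h)/N$. Hence, by \eqref{var},
\begin{equation}\label{high}
\Ex|(1-S_N)\varphi(y)|^2\leq2/N .
\end{equation}
By \eqref{hold} and \eqref{high}, $\mu(Y)=1$. The norm of $Y$ is lower semicontinuous on $\Cs$, so Lemma~\ref{dom} yields
\begin{equation}\label{Ymom}
\int\|u\|_Y^r\,d\rho(u)<\infty\qquad\text{for all }r<\infty .
\end{equation}

\begin{lemm}\label{reg}
Let $u\in L^1((s,t);\Cs)$, $h\in L^1((s,t);L^2(\la x\ra^{-2}dx))$ and $u_s,u_t\in\Cs$. Assume that
\[
i\la u_t-u_s,\psi\ra=\int_s^t\la u,H\psi\ra+\la h,\psi\ra\,d\tau,\qquad\psi\in C_0^\infty .
\]
Then $i(S_Nu_t-S_Nu_s)=\int_s^t(HS_Nu+S_Nh)\,d\tau$ in $L^2(\la x\ra^{-2}dx)$.
\end{lemm}
\begin{proof}
By mollification the identity holds for compactly supported $\psi\in W^{2,1}$, because $V\in L^1_{loc}$. Let $\psi=S_N\psi_0$ with $\psi_0\in C_0^\infty$. By \eqref{bern}, the functions $\la x\ra\psi$, $\la x\ra\psi'$ and $\la x\ra H\psi$ are in $L^2$. We may therefore test with $\theta(x/n)\psi$ and let $n\to\infty$. The claim follows from the symmetry of $S_N$ and $HS_N$.
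\end{proof}

\section{Uniqueness and stability for the nonlinear problem}\label{S5}
This section is deterministic, and the sign $\kappa$ plays no role in it.

\begin{prop}\label{stab}
Let $I=[0,T]$ and $u,v\in\X(I)$. Then
\[
\|\la x\ra^{-1}(u-v)\|_{L^k(I;L^2)}\leq C\|\la x\ra^{-1}(u(0)-v(0))\|^\vartheta .
\]
Here $C,\vartheta>0$ depend only on $T$, on the norms of $u,v$ in $L^k(I;Y)$, and on the integrals in {\rm(A)} or the threshold for $R$ in {\rm(B)}. In particular $u=v$ if $u(0)=v(0)$.
\end{prop}

The same holds for negative times, by the symmetry $u(t)\mapsto\bar u(-t)$.

\subsection{The equation for the difference}
Set $w=u-v$ and $\Lambda(t)=1+\|u(t)\|_Y+\|v(t)\|_Y$. We write
\[
\kappa(F(u)-F(v))=\A w=aw+b\bar w,\qquad(a,b)=\kappa\int_0^1(\partial_zF,\partial_{\bar z}F)(v+sw)\,ds .
\]
The coefficient $a$ is real. The differential of $F$ is homogeneous of degree $k-1$, and locally H\"older continuous of exponent $\min(1,k-1)$. Hence
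\begin{equation}\label{Abd}
|\A|\lesssim(|u|+|v|)^{k-1},\qquad\|\A(t)\|_{C^\alpha([x,x+1])}\lesssim\Lambda(t)^{k-1}\la x\ra^\eta .
\end{equation}
For dyadic $R\geq2$ we set
\[
\omega=\la x/R\ra^{-1},\qquad g=S_Rw,\qquad W=W_R=\omega g,\qquad\A_R=\theta(2x/R^3)\A .
\]

\begin{lemm}\label{eqW}
We have $W\in C(I;D(H))\cap W^{1,1}(I;L^2)$ and $(i\partial_t-H)W=\A_RW+f_0+f_1$, where
\[
\|f_0\|\lesssim\|W\|,\qquad\|S_Nf_0\|\lesssim\frac NR\|W\|\ \ (N\geq1),\qquad\|f_1\|\lesssim R^{-17\eta}\Lambda^{k-1}(\|W\|+\Lambda).
\]
\end{lemm}
\begin{proof}
By Lemma~\ref{reg} and \eqref{flux}, the equation holds with
\[
f_0=2\omega'g'+\omega''g=2(\omega'g)'-\omega''g,\qquad f_1=\omega[S_R,\A]w+(\A-\A_R)W .
\]
The first bound is \eqref{flux}. The second follows from $\|S_N\partial_x\|_{L^2\to L^2}\leq2N$ and $|\omega'|+|\omega''|\lesssim\omega/R$.

For the third, the definition of $Y$ and \eqref{bern} give
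\begin{gather*}
\|\omega\la x\ra^\eta(1-S_R)w\|\lesssim R^{\frac12+\eps+\eta}\|\la x\ra^{-\frac12-\eps}(1-S_R)w\|\lesssim R^{3\eta}\Lambda,\\
\|1_{|x|\geq R^3/2}\,\omega\la x\ra^\eta g\|\lesssim R^{-\frac12+9\eta}\|\la x\ra^{-\frac12-2\eps}g\|\lesssim R^{-\frac14}\Lambda .
\end{gather*}
The second line and \eqref{Abd} control $(\A-\A_R)W$, since $17\eta\leq1/4$. The two lines together give $\|\omega\la x\ra^\eta w\|\lesssim R^{3\eta}(\|W\|+\Lambda)$. As $S_R$ commutes with complex conjugation, \eqref{comm} applies to $[S_R,\A]$ and gains the factor $R^{-\alpha}=R^{-20\eta}$.
\end{proof}

\subsection{Growth of the difference}
\begin{lemm}\label{gr}
One can cut $I$ into finitely many intervals $[t_{j-1},t_j]$, independent of $R$, such that for every large dyadic $R$
\begin{equation}\label{step}
\sup_{[t_{j-1},t_j]}\|W_R\|\lesssim R^\eta\big(\|W_R(t_{j-1})\|+R^{-17\eta}\big).
\end{equation}
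\end{lemm}
\begin{proof}[Proof under {\rm(A)}]
We have $\|\A_R(t)\|_{L^\infty}\leq p(t)\log R$ with $p\in L^1(I)$. By Lemma~\ref{eqW},
\[
\frac d{dt}\|W\|\leq\big(C\Lambda^{k-1}+p\log R\big)\|W\|+C\Lambda^kR^{-17\eta}.
\]
It suffices to choose intervals on which $\int p\leq\eta$, and to apply Gronwall's lemma.
\end{proof}

\begin{proof}[Proof under {\rm(B)}]
We use (B) with $R^3$ in place of $R$, so that $E=3\log R$. Set
\[
N=e^{\delta E/2},\qquad G=\frac{C\delta E}{\log E}.
\]
Then $N=R^{o(1)}$ and $e^G=N^{o(1)}$ as $R\to\infty$. By (B1), $\|\A_R\|_{C^\alpha(I\times\R)}\leq N^{o(1)}$. Let $K\subset I$ be an interval of length at most $\delta$ with left endpoint $s$. By (B2), $\int_K\|\A_R\|_{L^\infty(J)}\,dt\leq G$ for every interval $J$ of length $N^2$. We claim that $\M=\sup_K\|W\|$ satisfies
\begin{equation}\label{claim}
\M\lesssim e^G\big(\|W(s)\|+R^{-17\eta}\big).
\end{equation}
Iterating $\lceil T/\delta\rceil$ times produces the factor $\exp\big(O(E^{13/20}+E/\log E)\big)=R^{o(1)}$. So \eqref{claim} implies \eqref{step} on the whole of $I$.

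Write $W^-=S_NW$ and $W^+=W-W^-$. Then $(i\partial_t-H)W^\pm=\A_RW^\pm+f^\pm$, with $f^-=[S_N,\A_R]W+S_N(f_0+f_1)$ and $f^+=f_0+f_1-f^-$. By \eqref{comm} and Lemma~\ref{eqW}, for some $c>0$ depending only on $k$,
\begin{equation}\label{fpm}
\int_K\|f^-\|\,dt\lesssim N^{-c}\M+R^{-17\eta},\qquad\int_K\|f^+\|\,dt\lesssim\delta\M+R^{-17\eta}.
\end{equation}

\emph{Low frequencies stay in a window of length $N^2$.} Let $\varpi_y=\la(x-y)/N\ra^{-1}$, and let $J_y$ be the interval of length $N^2$ centered at $y$. By \eqref{flux},
\[
\frac d{dt}\|\varpi_yW^-\|\leq\big(C+\|\A_R\|_{L^\infty(J_y)}\big)\|\varpi_yW^-\|+\|\varpi_yf^-\|+N^{o(1)}\|1_{J_y^c}\varpi_yW^-\| .
\]
We apply Gronwall's lemma for each $y$, and then take the norm in $L^2(dy/N)$. For every $x$ we have $\int\varpi_y(x)^2\,dy/N=\pi$, and the part $|x-y|>N^2/2$ of this integral is $O(1/N)$. Therefore
\begin{equation}\label{low}
\sup_K\|W^-\|\lesssim e^G\big(\|W(s)\|+N^{-c}\M+R^{-17\eta}\big).
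\end{equation}

\emph{High frequencies are not amplified.} Let $U=W^+$, and let $b$ now denote the coefficient of the conjugate in $\A_R$. Since $a$ is real,
\begin{equation}\label{hi}
\frac d{dt}\|U\|^2=2\Im\int b\,\bar U^2+O(\M\|f^+\|).
\end{equation}
We remove the first term by a normal form. Extend $b$ constantly in time outside $K$, and let $b_*$ be its mollification in $(t,x)$ at scale $N^{-1/4}$. Then $|b-b_*|\leq N^{-\alpha/4+o(1)}$, and the derivatives of $b_*$ of order at most two are bounded by $N^{1/2+o(1)}$.

We have $(i\partial_t-H)U=h$, where $h=(1-S_N)(\A_RW+f_0+f_1)$ satisfies $\int_K\|h\|\,dt\lesssim N^{o(1)}\M+R^{-17\eta}$. Both $U$ and $h$ are spectrally supported in $\{H\geq N^2\}$. Thus $Z=H^{-1}U$ satisfies $\|Z\|\leq N^{-2}\M$ and $\|\partial_xZ\|\leq N^{-1}\M$, and $\|H^{-1}h\|\leq N^{-2}\|h\|$. Using $H(b_*\bar Z)=b_*\bar U-2\partial_xb_*\,\partial_x\bar Z-\partial_x^2b_*\,\bar Z$, we find
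\[
\frac d{dt}\int b_*\bar U\bar Z=2i\int b_*\bar U^2+O\big(N^{-\frac12+o(1)}\M^2+N^{-2+o(1)}\M\|h\|\big).
\]
Hence the integral of $\int b\,\bar U^2$ over any subinterval of $K$ is $O(N^{-c}\M(\M+R^{-17\eta}))$. With \eqref{fpm} and \eqref{hi}, this gives
\[
\sup_K\|W^+\|^2\lesssim\|W(s)\|^2+\delta\M^2+\M R^{-17\eta}.
\]
We add this to \eqref{low}. As $\delta\to0$ and $e^GN^{-c}\to0$, the terms in $\M$ are absorbed for large $R$, and \eqref{claim} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
If $R'\geq2R$, then $S_R=S_RS_{R'}$ and $\la x/R\ra^{-1}\leq\la x/R'\ra^{-1}$. Therefore $\|W_R\|\lesssim\|W_{R'}\|$ by \eqref{bern}.

Let $n$ be the number of intervals in Lemma~\ref{gr}, and let $d=\|\la x\ra^{-1}w(0)\|$. Take a large dyadic $R$, set $R_j=R^{4^{n-j}}$, and assume that $R_0^2d\leq1$. Then $\|W_{R_0}(0)\|\lesssim R_0d\leq R_0^{-\eta}$. If $\|W_{R_{j-1}}(t_{j-1})\|\lesssim R_{j-1}^{-\eta}=R_j^{-4\eta}$, then \eqref{step} gives $\|W_{R_j}\|\lesssim R_j^{-\eta}$ on $[t_{j-1},t_j]$. By induction, $\|W_R\|\lesssim R^{-\eta}$ on $I$. Consequently
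\[
\|\la x\ra^{-1}w(t)\|\leq\|W_R(t)\|+\|\la x\ra^{-1}(1-S_R)w(t)\|\lesssim\Lambda(t)R^{-\eta}.
\]
We take $R$ as large as allowed, or let $R\to\infty$ if $d=0$. If no large $R$ is allowed, then $d\gtrsim1$ and the estimate is trivial.
\end{proof}

\section{Global well-posedness and measure invariance}\label{S6}
\subsection{A stationary solution}
We use the stationary case of the superposition principle \cite[Theorem 7.1]{AT}. Let $\nu$ be a Borel probability measure on $\R^\N$, and let $b_j\in L^1(d\nu)$ be Borel functions. Assume that $\int\sum_{j\leq d}b_j\partial_jg\,d\nu=0$ for all $d$ and all $g\in C_b^1(\R^d)$. Then, for every compact interval $I$, there is a random curve $\gamma\in C(I;\R^\N)$ such that $\gamma(t)$ has law $\nu$ for each $t$, and almost surely each $\gamma_j$ is absolutely continuous with $\dot\gamma_j=b_j(\gamma)$.

\begin{prop}\label{stat}
Let $I=[-T,T]$ with $T\geq1$. There is a random distributional solution $u\in C(I;\Cs)\cap L^k(I;Y)$ such that $u(t)$ has law $\rho$ for every $t$. For every unit square $Q\subset I\times\R$ and every large $R$,
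\begin{equation}\label{sq}
\mathbb P\big(\|u\|_{C^{1/8}(Q)}>C(\log R)^{k/2}\big)\leq R^{-10},
\end{equation}
with constants independent of $T$ and $Q$.
\end{prop}
\begin{proof}
Choose a sequence $(\psi_j)$ in $C_0^\infty$ such that every test function is the $C^2$ limit of a subsequence supported in a fixed compact set. The map $\iota(u)=((u,\psi_j))_j$ is continuous and injective from $\Cs$ to $\R^\N$. By the Lusin--Souslin theorem it is a Borel isomorphism onto a Borel set. By \eqref{liou}, the superposition principle applies to the image of $\rho$ under $\iota$, with $b_j=D_{i\psi_j}\circ\iota^{-1}$.

Put $u(t)=\iota^{-1}\gamma(t)$. For each $t$ this is defined almost surely and has law $\rho$. By \eqref{Ymom} and Fubini's theorem, $u\in L^k(I;Y)$ almost surely. For fixed $s<t$, the hypotheses of Lemma~\ref{reg} therefore hold almost surely with $h=\kappa F(u)$.

Let $r\geq2$. By Lemma~\ref{dom}, the $L^r(d\mathbb P)$ norms of $\|\la x-y\ra^{-1}u(\tau)\|$ and $\|\la x-y\ra^{-1}F(u(\tau))\|$ are $O(r^{k/2})$, uniformly in $y$ and $\tau$. Split $u=(1-S_N)u+S_Nu$. We use \eqref{high} and Lemma~\ref{dom} for the first part, and Lemma~\ref{reg}, \eqref{bern} and \eqref{point} for the second. This gives
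\[
\|u(t,y)-u(s,y)\|_{L^r(d\mathbb P)}\lesssim r^{k/2}\big(N^{-1/2}+N^3|t-s|\big).
\]
For $|t-s|\leq1$, the choice $N=|t-s|^{-2/7}$ gives the bound $r^{k/2}|t-s|^{1/7}$. The increments in space are $O(r^{1/2}|x-y|^{1/2})$. By Kolmogorov's chaining argument, $u$ has a jointly continuous modification with
\[
\big\|\|u\|_{C^{1/8}(Q)}\big\|_{L^r(d\mathbb P)}\lesssim r^{k/2}\qquad\text{uniformly for }r\geq200 .
\]
Taking $r=10\log R$ gives \eqref{sq}. By the Borel--Cantelli lemma, this modification satisfies (B1) and lies in $C(I;\Cs)$. It still solves the equation, because almost surely it has been changed only on a null set of times.
\end{proof}

In the cases where (A) is required, Lemma~\ref{growth} and Fubini's theorem show that $u\in\X(I)$ almost surely. In case (iii) of Theorem~\ref{T2}, the same conclusion follows from Proposition~\ref{peak} below.

\subsection{Proof of Theorem~\ref{main}}
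For an integer $T\geq1$, the set $\X([-T,T])$ is Borel in the Polish space $C([-T,T];\Cs)$. By Proposition~\ref{stab}, the continuous map $u\mapsto u(0)$ is injective on it. Its image $\Sigma_T$ is therefore Borel, and the inverse map is Borel. We have just seen that $\rho(\Sigma_T)=1$.

Let $\Sigma=\bigcap_T\Sigma_T$. By uniqueness, $\Sigma$ is exactly the set of data having a global solution which lies in $\X(I)$ for every compact $I$. This property is invariant under time translations. Thus $\Phi(t)\Sigma=\Sigma$ and, again by uniqueness, $\Phi(t+s)=\Phi(t)\Phi(s)$. The solution of Proposition~\ref{stat} satisfies $u(t)=\Phi(t)u(0)$ almost surely. Since $u(0)$ and $u(t)$ both have law $\rho$, this measure is invariant.

Finally, let $\kappa=1$ and let $R$ be dyadic. By \eqref{tail}, outside a set of measure $O(R^{-1})$ we have $|u(t,x)|\lesssim(\log R)^{2/(k+3)}$ for all $|x|\leq R$ and $t\in R^{-1}\mathbb Z\cap[-R,R]$. By \eqref{sq} the bound extends to all $|t|\leq R$. The Borel--Cantelli lemma gives \eqref{log}.\qed

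\section{Beyond the quintic power}\label{S7}
In this section $\kappa=1$, $V$ is bounded and $5<k\leq5.02$.

\begin{prop}\label{peak}
The solution of Proposition~\ref{stat} almost surely satisfies {\rm(B2)} for every large dyadic $R$.
\end{prop}

Recall that $E=\log R$ and $\delta=E^{-13/20}$. We set
\[
N=E^{8/15},\qquad L=E^{-7/15},\qquad n=\lceil E^{9/20}\rceil,\qquad\gamma=\frac{2(k-1)}{k+3}\in\Big(1,\frac{16}{15}\Big).
\]
Let $\phi\in C_0^\infty(-1,1)$ be nonnegative with integral one. Put $\phi_N=N\phi(N\cdot)$ and $v=\phi_N*u$, the convolution being in $x$. Let $\mathcal B$ be the family of sets $B\subset[-2R,2R]$ of diameter at most $2e^{\delta E}$ which are unions of at most $7n$ intervals $[j,j+1]$, $j\in\mathbb Z$. For large $R$,
\[
\#\mathcal B\leq CR(3e^{\delta E})^{7n}=R\,e^{O(E^{4/5})}\leq R^2 .
\]

\subsection{Bounds at fixed time}
\begin{lemm}\label{static}
Almost surely, for every large dyadic $R$, every $t\in I$ and every $B\in\mathcal B$,
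\begin{gather}
\|u(t)\|_{L^\infty([-2R,2R])}\lesssim E^{\frac2{k+3}},\qquad\|(u-v)(t)\|_{L^\infty([-2R,2R])}\lesssim E^{\frac7{30}},\label{s1}\\
\|\partial_xv(t)\|_{L^2(B)}^2+N^2\|(u-v)(t)\|_{L^2(B)}^2+\|u(t)\|_{L^{k+1}(B)}^{k+1}\lesssim E .\label{s2}
\end{gather}
\end{lemm}
\begin{proof}
We use \eqref{tail}, and Lemma~\ref{conc} for the following three seminorms. Their Gaussian means are estimated by \eqref{var}, and in each case $K\lesssim1$.
\begin{itemize}
\item $N^{1/2}|f(x)-\phi_N*f(x)|$, with $r=2$. Its mean is $O(1)$.
\item $\|\partial_x\phi_N*f\|_{L^2(B)}+N\|f-\phi_N*f\|_{L^2(B)}$, with $r=2$. Its mean is $O((N|B|)^{1/2})$, and $N|B|\lesssim E^{59/60}$.
\item $\|f\|_{L^{k+1}(B)}$, with $r=k+1$. Its mean is $O(|B|^{1/(k+1)})$.
\end{itemize}
Note that $(E/N)^{1/2}=E^{7/30}$. If the implicit constants are large, each inequality fails with probability at most $R^{-10}$ for given $t$, $x$ and $B$. We take a union bound over $t,x\in R^{-1}\mathbb Z$ and $B\in\mathcal B$, and apply the Borel--Cantelli lemma. By (B1), passing from the grid to arbitrary $t$ and $x$ changes each quantity by $O(R^{-1/8}E^C)$.
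\end{proof}

From now on the argument is deterministic. The function $v$ is smooth in $x$, is $C^1$ in $t$, and solves
\begin{equation}\label{eqv}
i\partial_tv+\partial_x^2v=\phi_N*(F(u)+Vu).
\end{equation}
By \eqref{s1}, $|\partial_tv|\lesssim(N^2+E^\gamma)E^{1/4}\lesssim E^{16/15+1/4}$ on $[-R,R]$. Using \eqref{s1} again,
\begin{equation}\label{mod}
|u(t,x)-u(s,x)|\lesssim E^{7/30}\qquad\text{if }|x|\leq R\text{ and }|t-s|\leq E^{-11/10}.
\end{equation}

Let $K$ and $J$ be as in (B2). We may assume that $|K|=\delta$ and that $J$ is closed. Cut $K$ into $n$ equal intervals, whose length is at most $E^{-11/10}$. In the $i$-th interval choose a time $t_i$, and choose a point $x_i\in J$ where $|u(t_i)|$ attains its maximum over $J$. Let $\chi$ be a smooth function with $0\leq\chi\leq1$, equal to $1$ at all the $x_i$ and supported within distance $1$ of them, with $\|\chi\|_{C^2}\lesssim1$. Let $B\in\mathcal B$ contain all the intervals $[x_i-3,x_i+3]$, and set $z=\chi v$. By \eqref{s1} and \eqref{mod},
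\begin{equation}\label{sel}
\|u(t)\|_{L^\infty(J)}\leq\|z(t)\|_{L^\infty}+CE^{7/30},\qquad t\in K .
\end{equation}

By \eqref{eqv}, $i\partial_tz+\partial_x^2z=|v|^{k-1}z+e$, where
\[
e=\chi\Big(\phi_N*(F(u)-F(v))+\big(\phi_N*F(v)-F(v)\big)+\phi_N*(Vu)\Big)+2\chi'\partial_xv+\chi''v .
\]
On the range allowed by \eqref{s1}, $F$ has Lipschitz constant $O(E^\gamma)$. Also $|u|^2+|u|^6\lesssim1+|u|^{k+1}$ and $|B|\lesssim E$. Thus \eqref{s2} gives, for $t\in K$,
\begin{equation}\label{zb}
\|e\|\lesssim E^{\gamma+\frac12}N^{-1}+E^{\frac12}\lesssim E^{\gamma-\frac1{30}},\qquad\|\partial_xz\|^2+\|z\|_{L^6}^6+\int_{\operatorname{supp}\chi}|v|^{k+1}\lesssim E .
\end{equation}
By H\"older's inequality,
\begin{equation}\label{mass}
M_L:=\sup_{t\in K,\,x\in\R}\int_{x-L}^{x+L}|z|^2\lesssim L^{\frac23}E^{\frac13}=E^{\frac1{45}},\qquad\|z\|\lesssim n^{\frac13}E^{\frac16}\lesssim E^{\frac{19}{60}}.
\end{equation}

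\subsection{A localized interaction Morawetz estimate}
\begin{lemm}\label{mor}
We have $\displaystyle\int_K\|z(t)\|_{L^\infty}^{\frac{k+7}2}\,dt\lesssim\delta E^{\gamma+\frac{22}{45}}$.
\end{lemm}
\begin{proof}
Set $r=|z|^2$, $j=\Im(\bar zz_x)$, $c_k=\frac{k-1}{k+1}$ and $P=c_k\chi^2|v|^{k+1}$. The equation for $z$ gives
\begin{align*}
r_t&=-2j_x+2\Im(\bar ze),\\
j_t&=-\partial_x\big(2|z_x|^2-\tfrac12r_{xx}+P+\Re(\bar ze)\big)+c_k(\chi^2)'|v|^{k+1}+2\Re(\bar ez_x).
\end{align*}
Let $\sigma(x)=\operatorname{sgn}(x)(1-|x|/L)_+$ and $\beta=L^{-1}1_{[-L,L]}$. Then $(\sigma*f)'=2f-\beta*f$. Moreover $|\sigma*r|\leq M_L$ and $0\leq\beta*r\leq M_L/L$. Consider
\[
Q(t)=\int(\sigma*r)\,j\,dx .
\]
Using $4(r|z_x|^2-j^2)=r_x^2$, we compute
\begin{align*}
Q'={}&\int\Big(2r_x^2-\tfrac12r_x\,\beta*r_x+2rP\Big)+\int\Big(2j\,\beta*j-(\beta*r)(2|z_x|^2+P)\Big)\\
&+\int(\sigma*r)\Big(c_k(\chi^2)'|v|^{k+1}+2\Re(\bar ez_x)\Big)+\int(2r-\beta*r)\Re(\bar ze)+2\int j\,\sigma*\Im(\bar ze).
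\end{align*}
Since $\|\beta\|_{L^1}=2$ and $rP\geq c_kr^{(k+3)/2}$, the first integral is at least
\[
\int r_x^2+2c_kr^{\frac{k+3}2}\gtrsim\int r^{\frac{k+3}4}|r_x|\gtrsim\|z\|_{L^\infty}^{\frac{k+7}2}.
\]
The Cauchy--Schwarz inequality in two variables gives
\[
\Big|\int j\,\beta*j\Big|\leq\int(\beta*r)|z_x|^2,\qquad\Big|\int j\,\sigma*\Im(\bar ze)\Big|\leq M_L\|z_x\|\|e\| .
\]
By \eqref{zb} and \eqref{mass}, the other four integrals are therefore bounded by a constant times
\[
\frac{M_L}LE+M_L\|z_x\|\|e\|+\|z\|_{L^6}^3\|e\|\lesssim E^{\frac{67}{45}}+E^{\gamma+\frac{22}{45}}+E^{\gamma+\frac7{15}}\lesssim E^{\gamma+\frac{22}{45}}.
\]
Finally, $|Q|\leq M_L\|z\|\|z_x\|\lesssim E^{\frac1{45}+\frac{19}{60}+\frac12}=\delta E^{\frac{67}{45}}$. Integrating over $K$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{peak}]
We have $k-1<\frac{k+7}2$. By \eqref{sel}, Lemma~\ref{mor} and H\"older's inequality in time,
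\[
\frac1\delta\int_K\|u(t)\|_{L^\infty(J)}^{k-1}\,dt\lesssim E^{(\gamma+\frac{22}{45})\frac{2(k-1)}{k+7}}+E^{\frac{7(k-1)}{30}}.
\]
Both exponents increase with $k$. At $k=5$ they equal $134/135$ and $14/15$, and at $k=5.02$ they are less than $0.998$. The left-hand side is thus at most $E/\log E$ for large $R$. This proves (B2), and completes the proof of Theorems~\ref{main}, \ref{T1} and~\ref{T2}.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{T3}}
Here $\Hs^1=H^1\cap L^2(x^2dx)$. By interpolation, for $0<s<1$ the space $\Hs^s$ is the same as for the harmonic oscillator. Hence (see \cite[Section 2]{BTT})
\[
\|f\|_{\Hs^s}^2\lesssim\int\la x\ra^{2s}|f|^2+\iint_{|x-y|\leq1}\frac{|f(x)-f(y)|^2}{|x-y|^{1+2s}}\,dx\,dy .
\]
We use \eqref{loc} with $l=\la x\ra^{-1}$, together with \eqref{var} and Lemma~\ref{dom}. For $r<\infty$ and $|x-y|\leq1$ we get
\[
\|u(x)\|_{L^r(d\rho)}\lesssim\la x\ra^{-\frac12},\qquad\|u(x)-u(y)\|_{L^r(d\rho)}\lesssim\min(|x-y|,\la x\ra^{-1})^{\frac12}.
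\]
Let $a\geq0$ and $0<s<\frac12$ satisfy $a+s<\frac{k-1}2$. Then H\"older's inequality gives
\[
\int\|\la x\ra^aF(u)\|_{\Hs^s}^2\,d\rho(u)\lesssim\int\la x\ra^{2a+2s-k}\,dx<\infty .
\]
By the invariance of $\rho$, almost every solution satisfies
\begin{equation}\label{Fs}
\la x\ra^aF(u)\in L^2_{loc}(\R;\Hs^s).
\end{equation}
Since $L^2(\la x\ra^{-2}dx)\subset\Hs^{-1}$, Lemma~\ref{reg} with $N\to\infty$ gives the Duhamel formula
\[
u(t)-e^{-itH}f=-i\kappa\,e^{-itH}\int_0^te^{i\tau H}F(u(\tau))\,d\tau .
\]
The first claim follows from \eqref{Fs} with $a=0$.

Now let $V=x^2$ and $a>\frac12$. We may assume that $k>2$. The local smoothing estimate for the harmonic oscillator (see \cite[Section 6]{BTT}) is
\[
\|\la x\ra^{-a}H^{1/4}e^{-itH}g\|_{L^2([0,2\pi]\times\R)}\lesssim\|g\| .
\]
By duality, for any interval $K$ of length at most $2\pi$, the bound
\[
\Big\|\int_Ke^{i\tau H}\la x\ra^{-a}G(\tau)\,d\tau\Big\|_{\Hs^{s+1/2}}\lesssim\|G\|_{L^2(K;\Hs^s)}
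\]
holds for $s=0$. It holds for $s=1$ because $(x+\partial_x)e^{i\tau H}=e^{2i\tau}e^{i\tau H}(x+\partial_x)$, and for $0<s<1$ by interpolation. We apply it to $G=\la x\ra^aF(u)$ with $a$ close to $\frac12$, and use \eqref{Fs}. This shows that the Duhamel integral is continuous with values in $\Hs^{s+1/2}$ whenever $s+\frac12<\min(1,\frac{k-1}2)$.\qed

\end{document}
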